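\documentclass[a4paper,12pt]{amsart}
\usepackage[top=3cm,bottom=3cm,outer=2.5cm,inner=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\divsr}{div}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
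\newtheorem{remark}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{notation}[prop]{Notation}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title[Adjoint sections on subvarieties and very ampleness]{Adjoint sections on
arbitrary subvarieties and an improvement to the effective very ampleness of
Demailly and Siu}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C20 (primary), 14F18, 32J25 (secondary)}

\begin{abstract}
Let $L$ be an ample line bundle on a complex projective manifold $X$ of
dimension $n$. The first half of this paper shows that the restriction of
$H^0(X,K_X+23nL)$ to any subvariety, however singular, has rank at least
exponential in the dimension of that subvariety. The second half combines this
with an extension theorem for jets. It is proved that $j(K_X+23nL)$ is very
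ample for $j\geq 4\log(n+4)$, and that $2K_X+mL$ is very ample for
$m\geq 5(n+1)^{4+\log n}$. Earlier results required $j$ to be linear and $m$ to
be exponential in $n$. In particular, Fujita's very ampleness conjecture holds
up to a factor $O(\log n)$ for Fano manifolds, Calabi--Yau manifolds and
canonically polarised manifolds.
\end{abstract}

\maketitle

\section{Introduction}

This work is concerned with the extension of adjoint sections across a jump of
multiplier ideal sheaves, the problem studied by Demailly in \cite{Dem16} and by
Chan and Choi in \cite{CC}. The case treated here is the one which governs
Fujita's very ampleness conjecture. The section to be extended is a jet at a
point, and the jump need not be the first one, so the pairs which occur need not
be \emph{log-canonical (lc)}.

Two main results are proved. The first is a \emph{lower bound for the number of
sections on an arbitrary subvariety which extend to the ambient manifold}
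(Theorem \ref{thm:rank-intro}). The subvariety is not assumed to be an lc
centre, and neither its degree nor its singularities enter the bound.

The second is an \emph{effective very ampleness theorem} (Theorem
\ref{thm:main-intro}). It replaces the exponential bound of Demailly and Siu for
$2K_X+mL$ by a quasi-polynomial one. It also brings the bound for $K_X+mL$ from
$O(n^2)$ down to $O(n\log n)$ whenever $nL-K_X$ is nef (Corollary
\ref{cor:main-intro}), where the conjectured bound is $n+2$. The conjecture
itself is not proved here; what is missing is stated in Section
\ref{sec:questions}.

\subsection{Background}

Chan and Choi introduced their lc-measures in \cite{CC} as a step towards the
conjecture on dlt extension. Following the preprint \cite{OAI-abundance} on log
abundance, dlt extension theorems have now been obtained by Cao and P\u aun
\cite{CP} and, in the K\"ahler setting, by Li, Wang, Zhou and Zhu \cite{LWZZ}.

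The other classical test for the theory of extension is Fujita's conjecture
\cite{Fuj}. For an ample line bundle $L$ on a projective manifold $X$ of
dimension $n$, it predicts that $K_X+mL$ is globally generated for $m\geq n+1$
and very ample for $m\geq n+2$. For global generation, Angehrn and Siu \cite{AS}
gave a quadratic bound, Ghidelli and Lacini \cite{GL} a bound of order
$n\log\log n$, and Han \cite{Han} a linear one. The sharp bound is the subject
of the preprint \cite{OAI-Fujita}.

Much less is known about very ampleness; see \cite{Dao} for the known cases. To
the author's knowledge, the best estimates valid for all $(X,L)$ are the
following two.
\begin{itemize}
\item By the work of Demailly and Siu (\cite{Dem93}, \cite{Siu96},
  \cite{Dem96}), $2K_X+mL$ is very ample for $m\geq 2+\binom{3n+1}{n}$. This
  grows roughly like $(27/4)^n$.
\item If $A=K_X+mL$ is ample and globally generated, then $(n+2)A$ is very ample
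  by Castelnuovo--Mumford regularity (\cite[\S1.8]{Laz}). Even with the sharp
  bound for global generation, this gives only a bound of order $n^2$ when $K_X$
  is trivial or equal to $\pm L$.
\end{itemize}

The difficulty with tangent vectors is the following. To prescribe a value at a
point $x$, one works with pairs which are lc at $x$, and the multiplicity of a
minimal lc centre is bounded in terms of $n$. To prescribe a derivative, one has
to pass the lc threshold. The subvarieties along which the multiplier ideal
jumps may then be embedded ones, and no such bound on their multiplicities is
available. The approach of this paper is to prove an estimate which holds for
\emph{every} subvariety, so that these multiplicities never have to be known.

\subsection{Notation}

\begin{notation}
Throughout, $X$ is a connected complex projective manifold of dimension
$n\geq1$ and $L$ is an ample line bundle on $X$. Line bundles are written
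additively. A subvariety is closed, reduced and irreducible. The ideal sheaves
of a subvariety $Y$ and of a point $y$ are denoted by $\II_Y$ and $\fm_y$, and
the zero set of an ideal sheaf $\fa$ by $V(\fa)$. Logarithms are natural and $e$
is their base.
\end{notation}

\begin{notation}
For a non-zero ideal sheaf $\fa$ with local generators $g_i$, set
$\phi_\fa:=\log\sum_i|g_i|^2$, which is well defined up to a locally bounded
function. For an effective $\QQ$-divisor $D$, the potential $\phi_D$ is defined
by linearity. A \emph{weight} is a finite sum $\vphi=\sum_i c_i\phi_{\fa_i}$
with $c_i\in\RR_{\geq0}$. Its multiplier ideal sheaf $\II(\vphi)$ consists of
the germs $f$ such that $|f|^2e^{-\vphi}$ is locally integrable.
\end{notation}

\begin{notation}
For a prime divisor $E$ over $X$, its centre is denoted by $c_X(E)$ and its log
discrepancy with respect to $(X,D)$ by $a(E,D)$. An \emph{lc centre} of $(X,D)$
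is a subvariety $c_X(E)$ with $a(E,D)=0$ such that $(X,D)$ is lc at its generic
point. For convenience, $X$ itself is also counted as an lc centre.
\end{notation}

\subsection{Basic setup}\label{sec:setup}

The proofs rely on the following published results. None of the recent preprints
mentioned above is assumed.

\begin{enumerate}[label=(F\arabic*),itemsep=6pt]
\item\label{F:Nadel} \emph{Nadel vanishing} (\cite[\S9.4]{Laz}). Let $B$ be an
  effective $\QQ$-divisor, and let $A_i$ be line bundles such that each
  $A_i\otimes\fa_i$ is globally generated. If $F$ is a line bundle and
  $F-B-\sum_i c_iA_i$ is ample, then
  \[
    H^1\Bigl(X,(K_X+F)\otimes\II\bigl(\phi_B+\textstyle\sum_i c_i\phi_{\fa_i}\bigr)\Bigr)=0 .
  \]

\item\label{F:Skoda} \emph{Skoda's theorem} (\cite[\S9.6]{Laz}). If $\fl$ is
  generated by $d$ functions, then
  \[
    \II\bigl(\psi+(d+s)\phi_\fl\bigr)\subset\fl^{\,s+1}\cdot\II(\psi)
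  \]
  for every weight $\psi$ and every integer $s\geq0$.

\item\label{F:sum} \emph{The summation formula} of Musta\c t\u a \cite{Mus} and
  Takagi \cite{Tak}, in the form given by Jow and Miller \cite{JM}. For every
  weight $\psi$ and every $c\geq0$,
  \[
    \II(\psi+c\,\phi_{\fa+\fc})\subset
    \sum_{0\leq\nu\leq c}\II\bigl(\psi+(c-\nu)\phi_\fa+\nu\,\phi_\fc\bigr).
  \]

\item\label{F:lc} \emph{Minimal lc centres} (\cite{Kaw97}, \cite{Kaw98}; see
  \cite{FG} for the local statement). Suppose that $D$ is an effective
  $\QQ$-divisor and $(X,D)$ is lc at $y$. There are finitely many lc centres,
  and among those through $y$ there is a smallest one, say $Y$. Near $y$, the
  variety $Y$ is normal and Cohen--Macaulay, and it carries an effective
  $\QQ$-divisor $\Delta$ such that $(Y,\Delta)$ is Kawamata log-terminal (klt).
\end{enumerate}

In \ref{F:Skoda} and \ref{F:sum}, the case of a weight $\psi$ with real
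coefficients follows from the rational case, since a multiplier ideal does not
change when its coefficients are slightly increased.

\subsection{Adjoint sections on subvarieties}

For a line bundle $A$ and a subvariety $Z$, write
\[
  h^0(X|Z,A):=\dim\operatorname{Im}\bigl(H^0(X,A)\to H^0(Z,A|_Z)\bigr).
\]

\begin{thm}[Theorem \ref{thm:rank} and Corollary \ref{cor:rank}]\label{thm:rank-intro}
Let $Z\subset X$ be any subvariety of dimension $d\geq1$, and let $m$ and $r$ be
positive integers.
\begin{enumerate}
\item If $m\geq 23n$, then
  $h^0(X|Z,K_X+mL)>2\binom{n+\lfloor d/4\rfloor}{n}$.
\item If $m\geq 5n(1+r^{1/d})$, then $h^0(X|Z,K_X+mL)>r$.
\end{enumerate}
\end{thm}

Demailly and Siu count sections on a subvariety by Riemann--Roch. To extend
these sections one needs a vanishing theorem, so the subvariety has to come from
a multiplier ideal. Here the count is made by interpolation instead: given $r$
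points of $Z$, a section is constructed which vanishes at all of them but not on
$Z$. Only lc centres \emph{containing $Z$} have to be cut down in this
construction. They have dimension at least $d$, so the $r$ points cost a factor
$r^{1/d}$ rather than $r$. The cutting follows Helmke \cite{Hel}, and it uses
Han's estimate for the multiplicity of a minimal lc centre, which is reproved in
Section \ref{sec:mult}.

\subsection{Improved effective very ampleness}

\begin{thm}[see Theorem \ref{thm:main} for a more general statement]\label{thm:main-intro}
For every complex projective manifold $X$ of dimension $n$ and every ample line
bundle $L$ on $X$,
\begin{enumerate}
\item $j(K_X+23nL)$ is very ample for every integer $j\geq4\log(n+4)$;
\item $2K_X+mL$ is very ample for every integer $m\geq5(n+1)^{4+\log n}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main-intro}
If $\tau\geq0$ and $\tau L-K_X$ is nef, then $K_X+mL$ is very ample for every
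integer $m\geq4(23n+\tau)\log(n+4)$. Moreover, for every integer
$m\geq96\,n\log(n+4)$,
\begin{enumerate}
\item $K_X+mL$ is very ample if $nL-K_X$ is nef;
\item $mL$ is very ample if $-K_X$ is nef, for example if $X$ is Fano or
  Calabi--Yau;
\item $mK_X$ is very ample if $K_X$ is ample.
\end{enumerate}
\end{cor}

The example of $\PP^n$ shows that the bound in statement (1) of the corollary is
optimal up to a factor $O(\log n)$. The constants have not been optimised. The
bound in Theorem \ref{thm:main-intro}(2) is already smaller than
$\binom{3n+1}{n}$ at $n=10$, whereas the corollary improves on the quadratic
bound only when $n$ is several hundred.

The link between the two theorems is as follows. Vanishing to order
$\lfloor d/4\rfloor+1$ at a point $x$ imposes at most
$\binom{n+\lfloor d/4\rfloor}{n}$ conditions. By Theorem \ref{thm:rank-intro},
the sections of $A=K_X+23nL$ which vanish to this order at $x$ therefore have a
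base locus of dimension less than $d$. These linear systems are used in turn,
for $d=n,\dots,1$, to push the jump of the multiplier ideal into smaller and
smaller dimension. The step in dimension $d$ costs on average about $4/d$ copies
of $A$, and the logarithm is the sum of these costs. The bookkeeping needs the
notion of deficit, due to Ein--Lazarsfeld and Helmke (see \cite{Ein},
\cite{Hel}), in a form which is valid beyond the lc threshold.

That form is set up in Section \ref{sec:deficit}. Theorem \ref{thm:rank-intro}
is proved in Section \ref{sec:rank}, and Theorem \ref{thm:main-intro} in Section
\ref{sec:very-ample}.

\subsection{Further questions}\label{sec:questions}

\begin{enumerate}
\item For $K_X+mL$ itself, the bound in Corollary \ref{cor:main-intro} involves
  $\tau$. No bound depending on $n$ alone is obtained here, because the sections
  used in Section \ref{sec:very-ample} carry a copy of $K_X$. Can this
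  dependence be removed?
\item Can $4\log(n+4)$ in Theorem \ref{thm:main-intro}(1) be replaced by an
  absolute constant?
\item Is $h^0(X|Z,K_X+mL)\geq\binom{m-n-1+d}{d}$ for all $m\geq n+1$? Equality
  holds for a linear subspace of $\PP^n$, and the case $d=0$ is Fujita's
  freeness statement.
\end{enumerate}

\section{The deficit of a jet functional}\label{sec:deficit}

The following data are fixed in this section: a non-empty finite set
$S\subset X$ with ideal sheaf $\fm$, an integer $s\geq0$, an effective
$\QQ$-divisor $B$, and a non-zero linear functional
\[
  \xi\colon\bigoplus_{x\in S}\II(\phi_B)_x\longrightarrow\CC
  \qquad\text{which vanishes on }\bigoplus_{x\in S}\fm_x^{s+1}\,\II(\phi_B)_x .
\]
For an ideal $\JJ\subset\II(\phi_B)$, write $\xi(\JJ)$ for
$\xi\bigl(\bigoplus_{x\in S}\JJ_x\bigr)$. Only germs along $S$ matter, so ideals
and weights need only be defined on a neighbourhood of $S$.

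\subsection{Admissible weights and critical ideals}

\begin{definition}
A weight $\vphi$ is \emph{admissible} if
$\xi\bigl(\II(\phi_B+t\vphi)\bigr)\neq0$ for all $t\in[0,1)$. The \emph{deficit}
of an admissible weight is
\[
  \dfc(\vphi):=\sup\{\theta\geq0 \mid \vphi+\theta\phi_\fm\text{ is admissible}\}.
\]
An ideal $\fc$ is \emph{critical} for an admissible weight $\vphi$ if either
$\fc=0$, or $\vphi+\nu\phi_\fc$ fails to be admissible for every $\nu>0$.
\end{definition}

The zero weight is admissible. A weight remains admissible when its coefficients
are lowered or its ideals are enlarged.

\begin{lemma}\label{lem:closed}
Let $\vphi_i$ and $\vphi$ be weights formed from the same finite list of ideals,
such that the coefficients of $\vphi_i$ converge to those of $\vphi$. If
$\xi\bigl(\II(\phi_B+\vphi_i)\bigr)\neq0$ for all $i$, then $\vphi$ is
admissible. In particular, admissibility is a closed condition on the
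coefficients.
\end{lemma}

\begin{proof}
Fix $t<1$. For large $i$, each coefficient of $t\vphi$ is at most the
corresponding coefficient of $\vphi_i$, so
$\II(\phi_B+t\vphi)\supset\II(\phi_B+\vphi_i)$. For the last claim, apply the
first one to $(1-\frac1i)\vphi_i$.
\end{proof}

The next statement says that, as far as admissibility is concerned, one may
compute modulo a critical ideal.

\begin{prop}\label{prop:absorb}
Let $\fc$ be critical for the admissible weight $\vphi$. Let $\psi$ be a weight,
$\fa$ a non-zero ideal and $c\geq0$. If $\vphi+\psi+c\,\phi_{\fa+\fc}$ is
admissible, then so is $\vphi+\psi+c\,\phi_\fa$.
\end{prop}

\begin{proof}
Assume that $\fc\neq0$, and take a sequence $t_i\to1^-$. By \ref{F:sum} and the
linearity of $\xi$, there are $\nu_i\in[0,c]$ such that $\xi$ does not vanish on
\[
  \II\Bigl(\phi_B+t_i\bigl(\vphi+\psi+(c-\nu_i)\phi_\fa+\nu_i\phi_\fc\bigr)\Bigr).
\]
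After passing to a subsequence, $\nu_i$ converges to some $\nu$. By Lemma
\ref{lem:closed}, the weight $\vphi+\psi+(c-\nu)\phi_\fa+\nu\phi_\fc$ is
admissible. Hence so is $\vphi+\nu\phi_\fc$, and this forces $\nu=0$.
\end{proof}

\subsection{Computation with deficits}

\begin{prop}\label{prop:deficit}
Let $\fc$ be critical for the admissible weight $\vphi$.
\begin{enumerate}
\item\label{item:cap} If $d\geq1$ is an integer and $V(\fc)$ has dimension at
  most $d$ at each point of $S$, then $\dfc(\vphi)\leq d+s$.
\item\label{item:drop} If $0\neq\fb\subset\fm^k+\fc$ and $\vphi+c\,\phi_\fb$ is
  admissible, then
  \[
    0\leq\dfc(\vphi+c\,\phi_\fb)\leq\dfc(\vphi)-ck .
  \]
\end{enumerate}
\end{prop}

\begin{proof}
(1) For each $x\in S\cap V(\fc)$, the maximal ideal of $\OO_{X,x}/\fc_x$ has a
reduction generated by $d$ elements. Being a reduction depends only on the
classes of the generators modulo $\fm_x^2$, so the generators can be chosen at
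all points of $S$ at once. Thus there are a non-zero ideal $\fl\subset\fm$
generated by $d$ functions and an integer $N$ such that, near $S$,
\[
  \fm^{N+p}\subset\fl^{\,p}+\fc\qquad\text{for all }p\geq1 .
\]
Suppose that $\vphi+\theta\phi_\fm$ is admissible. Then so is
$\vphi+\frac{\theta}{N+p}\phi_{\fl^p+\fc}$. By Proposition \ref{prop:absorb},
the weight $\vphi+\frac{p\theta}{N+p}\phi_\fl$ is admissible too. On the other
hand, \ref{F:Skoda} gives
\[
  \II\bigl(\phi_B+(d+s)\phi_\fl\bigr)\subset\fm^{s+1}\,\II(\phi_B),
\]
and $\xi$ vanishes on the right-hand side. Therefore
$\frac{p\theta}{N+p}\leq d+s$. Now let $p\to\infty$.

(2) Suppose that $\vphi+c\,\phi_\fb+\theta\phi_\fm$ is admissible. Then so is
$\vphi+\theta\phi_\fm+c\,\phi_{\fm^k+\fc}$. By Proposition \ref{prop:absorb}, so
is $\vphi+(\theta+ck)\phi_\fm$. Hence $\theta+ck\leq\dfc(\vphi)$.
\end{proof}

Taking $\fc=0$ shows that every deficit is at most $n+s$. Note that only the
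dimension of $V(\fc)$ appears in the proposition, and not its multiplicity.

\subsection{Illustration}

\begin{example}[The lc case]\label{eg:lc}
Let $S=\{y\}$, $B=0$ and $s=0$, and let $\xi$ be the evaluation at $y$. For an
effective $\QQ$-divisor $D$, the weight $\phi_D$ is admissible if and only if
$(X,D)$ is lc at $y$. Its deficit, denoted by $\dfc_y(D)$, is then the lc
threshold of $\fm_y$ with respect to $(X,D)$. Computing on a log-resolution of
$D$ and $\fm_y$ shows that $\dfc_y(D)=0$ if and only if $\{y\}$ is an lc centre.
The ideal $\II_Y$ of any lc centre $Y$ through $y$ is critical. In this case,
Proposition \ref{prop:deficit} gives the inequalities on which the induction in
\cite{Hel} is based.
\end{example}

\begin{example}
Let $n\geq2$, $S=\{x\}$, $B=0$ and $s=1$, and let $\xi=\partial/\partial z_1|_x$
in coordinates centred at $x$. The weight $\log|z_2|^2$ is admissible, the ideal
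$(z_2)$ is critical for it, and its deficit is $n$. So Proposition
\ref{prop:deficit}(\ref{item:cap}) is sharp. The weight $2\log|z_1|^2$ is also
admissible, with critical ideal $(z_1)$, although it is not lc.
\end{example}

\section{Sections on an arbitrary subvariety}\label{sec:rank}

\subsection{Multiplicity of minimal lc centres}\label{sec:mult}

The following estimate, together with the idea of deriving it from the second
Hilbert coefficient, is due to Han \cite{Han}. A proof of the form needed here
is included for completeness.

\begin{lemma}\label{lem:mult}
Let $D$ be an effective $\QQ$-divisor such that $(X,D)$ is lc at $y$. Let $Y$ be
the smallest lc centre through $y$, and suppose that $p:=\dim Y\geq1$. Then
\[
  \mult_yY\leq\Bigl(\frac{2en}{p}\Bigr)^{p/2}.
\]
\end{lemma}

\begin{proof}
Set $\mu:=\mult_yY$ and $R:=\OO_{Y,y}$, and let $\fn$ be the maximal ideal of
$R$. If $p=1$ or $p=n$, then $\mu=1$ by \ref{F:lc}. Assume that $2\leq p<n$.

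Let $g\colon W\to Y^\nu$ be the normalised blow-up at $y$ of the normalisation
$Y^\nu$ of $Y$, and write $\fn\cdot\OO_W=\OO_W(-G)$. Then $(-G)^p=-\mu$. For
$k\gg0$, the direct image of $\OO_W(-kG)$ is the integral closure
$\overline{\fn^k}$ and the higher direct images vanish. Asymptotic Riemann--Roch
on the normal projective variety $W$ gives
\[
  \dim R/\overline{\fn^k}=\chi(\OO_{Y^\nu})-\chi\bigl(\OO_W(-kG)\bigr)
  =\frac{\mu}{p!}k^p+\frac{K_W\cdot(-G)^{p-1}}{2(p-1)!}k^{p-1}+O(k^{p-2}).
\]
Since $p\geq2$, the number $K_W\cdot(-G)^{p-1}$ can be computed near
$g^{-1}(y)$. There, with $\Delta$ as in \ref{F:lc},
\[
  K_W=g^*(K_Y+\Delta)-\widetilde\Delta+\sum_i(a_i-1)G_i ,\qquad a_i>0,
\]
where $\widetilde\Delta$ is the strict transform and the $G_i$ are the
components of $G$. The first term contributes $0$. As $-G$ is $g$-ample, one has
\[
  -\widetilde\Delta\cdot(-G)^{p-1}=\widetilde\Delta\cdot G\cdot(-G)^{p-2}\geq0
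  \qquad\text{and}\qquad G_i\cdot(-G)^{p-1}>0 .
\]
Since $\sum_iG_i\leq G$, it follows that
$K_W\cdot(-G)^{p-1}\geq-G\cdot(-G)^{p-1}=-\mu$. Hence
\begin{equation}\label{eq:lower}
  \dim R/\fn^k\geq\frac{\mu}{p!}k^p-\frac{\mu}{2(p-1)!}k^{p-1}+O(k^{p-2}).
\end{equation}

Choose coordinates $z_1,\dots,z_n$ on $X$ centred at $y$ such that
$z_1,\dots,z_p$ generate a reduction of $\fn$. Since $R$ is Cohen--Macaulay,
$R/(z_1,\dots,z_p)$ has dimension $\mu$. Take a basis of it which consists of
monomials $b_1,\dots,b_\mu$ in $z_{p+1},\dots,z_n$. These monomials generate the
completion of $R$ over $\CC[[z_1,\dots,z_p]]$. So, for $k\gg0$,
\begin{align*}
  \dim R/\fn^k&\leq\sum_{i=1}^\mu\binom{k-\deg b_i+p-1}{p}\\
  &=\frac{\mu}{p!}k^p+\Bigl(\frac{(p-1)\mu}{2}-\sum_i\deg b_i\Bigr)
    \frac{k^{p-1}}{(p-1)!}+O(k^{p-2}).
\end{align*}
Comparison with \eqref{eq:lower} shows that the average degree of the $b_i$ is
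at most $a:=p/2$. Put $c:=n-p$ and $q:=a/(a+c)$. The $b_i$ are distinct
monomials in $c$ variables, so Jensen's inequality gives
$\mu q^a\leq\sum_iq^{\deg b_i}\leq(1-q)^{-c}$. Therefore
\[
  \mu\leq\Bigl(\frac{a+c}{a}\Bigr)^a\Bigl(1+\frac ac\Bigr)^c
  \leq\Bigl(\frac{2n}{p}\Bigr)^{a}e^{a}. \qedhere
\]
\end{proof}

\subsection{Cutting down the lc centres which contain a subvariety}

\begin{prop}\label{prop:cut}
Let $Z\subset X$ be a subvariety, possibly a point, and let $\Sigma\subset Z$ be
a set of at most $r$ points. Let $\rho_1\geq\dots\geq\rho_n$ be rational numbers
such that
\begin{equation}\label{eq:rho}
  \rho_p>r^{1/p}\sqrt{2en/p}\qquad\text{for }\max\{1,\dim Z\}\leq p\leq n .
\end{equation}
Let $D_0$ be an effective $\QQ$-divisor such that $(X,D_0)$ is lc at the generic
point of $Z$. Then there is a $\QQ$-divisor $D\geq D_0$ such that
\begin{enumerate}
\item $D-D_0\sim_\QQ tL$ with $0\leq t\leq\rho_1+\dots+\rho_n$;
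\item\label{item:lc-generic} $(X,D)$ is lc at the generic point of $Z$;
\item\label{item:settled} for each $y\in\Sigma$ there is a prime divisor $E$
  over $X$ with $a(E,D)\leq0$ and $y\in c_X(E)$, such that either $c_X(E)=\{y\}$
  or $c_X(E)\not\supset Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider any $D\geq D_0$ which satisfies (\ref{item:lc-generic}). By \ref{F:lc},
applied at a general point of $Z$, there is a smallest lc centre $Y=Y(D)$ which
contains $Z$. Call a point $y\in\Sigma$ \emph{pending} for $D$ if
(\ref{item:settled}) fails at $y$. Increasing $D$ creates no new pending points.

Let $y$ be pending. Then $(X,D)$ is lc at $y$, because the centre of a divisor
with negative log discrepancy cannot contain $Z$. Moreover, every lc centre
through $y$ contains $Z$, and $\{y\}$ is not an lc centre. So $Y$ is the
smallest lc centre through $y$, and $\dim Y\geq\max\{1,\dim Z\}$. Consequently,
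Lemma \ref{lem:mult} applies to $Y$ at $y$. Also, $\dfc_y(D)\leq\dim Y$ by
Example \ref{eg:lc} and Proposition \ref{prop:deficit}(\ref{item:cap}).

The divisor $D$ is now increased in steps. Along with it a rational number
$\delta\geq0$ is carried, such that
\begin{equation}\label{eq:invariant}
  \dfc_y(D)\leq\delta\leq\dim Y(D)\qquad\text{for all pending }y .
\end{equation}
Start with $D=D_0$ and $\delta=\dim Y(D_0)$, and stop as soon as no point is
pending.

Suppose that some point is pending, and set $p:=\dim Y$. Let $k$ be large and
divisible. Since $L^p\cdot Y\geq1$,
\[
  h^0(Y,k\rho_pL)\geq\frac{\rho_p^p}{p!}k^p+O(k^{p-1}),
\]
while Lemma \ref{lem:mult} gives
\[
  \sum_{y\text{ pending}}\dim\OO_{Y,y}/\fm_y^k\OO_{Y,y}
  \leq\frac{r\,(2en/p)^{p/2}}{p!}k^p+O(k^{p-1}).
\]
By \eqref{eq:rho} and Serre vanishing, there is $\sigma\in H^0(X,k\rho_pL)$
which does not vanish identically on $Y$ and lies in $\fm_y^k+\II_Y$ for every
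pending $y$. Put $G:=\frac1k\divsr\sigma\sim_\QQ\rho_pL$. Let $c$ be the largest
number in $[0,\delta]$ such that $D':=D+cG$ satisfies (\ref{item:lc-generic});
it is rational. If $y$ is pending for $D'$, then it is pending for $D$, and
Proposition \ref{prop:deficit}(\ref{item:drop}) with $\fc=\II_Y$ yields
\begin{equation}\label{eq:drop}
  \dfc_y(D')\leq\delta-c .
\end{equation}

If $c=\delta$, then \eqref{eq:drop} would make $\{y\}$ an lc centre of $(X,D')$.
So no point is pending for $D'$ in this case.

If $c<\delta$, then by the maximality of $c$ there is an lc centre of $(X,D')$
which contains $Z$ and lies in $\supp G$. Now $Y$ is still an lc centre of
$(X,D')$, and $Y\not\subset\supp G$. Hence $Y(D')\subsetneq Y$. Replace $D$ by
$D'$ and $\delta$ by $\min\{\delta-c,\dim Y(D')\}$. Then \eqref{eq:invariant}
holds again, by \eqref{eq:drop} and the second paragraph of the proof.

The process stops because $\dim Y$ decreases. Since $\delta\leq p$, the step
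just described adds to $t$ the amount
\[
  c\rho_p\leq\int_{\delta-c}^{\delta}\rho_{\lceil u\rceil}\,du .
\]
The intervals $(\delta-c,\delta]$ of the various steps are disjoint and lie in
$(0,n]$. Therefore $t\leq\rho_1+\dots+\rho_n$.
\end{proof}

\subsection{Proof of the lower bound for the rank}

\begin{thm}\label{thm:rank}
Let $Z\subset X$ be a subvariety of dimension $d\geq1$. If $m$ and $r$ are
positive integers such that
\begin{equation}\label{eq:m}
  m>\sum_{p=1}^n\bigl(1+r^{1/\max\{p,d\}}\bigr)\sqrt{\frac{2en}{p}}\;,
\end{equation}
then $h^0(X|Z,K_X+mL)>r$.
\end{thm}

\begin{proof}
Set $A:=K_X+mL$, and suppose that $h^0(X|Z,A)\leq r$. As $Z$ is reduced, there
is a set $\Sigma\subset Z$ of at most $r$ points such that every section of $A$
which vanishes on $\Sigma$ vanishes on $Z$.

Apply Proposition \ref{prop:cut} to $Z$, $\Sigma$ and $D_0=0$, with $\rho_p$
slightly larger than $r^{1/\max\{p,d\}}\sqrt{2en/p}$. This gives a divisor
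$D_1$, and for each $y\in\Sigma$ a prime divisor $E_y$ over $X$ with
$a(E_y,D_1)\leq0$ and $y\in c_X(E_y)$. Since $d\geq1$, none of the centres
$c_X(E_y)$ contains $Z$. For $q\gg0$, choose $H\in|qL|$ which contains all these
centres but not $Z$. Put $D_2:=D_1+\eta H$ for a small rational $\eta>0$. Then
$(X,D_2)$ is lc at the generic point of $Z$, but at no point of $\Sigma$.

Pick a point $z\in Z$ at which $(X,D_2)$ is lc. Apply Proposition \ref{prop:cut}
again, now with $\{z\}$ in place of both $Z$ and $\Sigma$, with $D_0=D_2$, and
with $\rho_p$ slightly larger than $\sqrt{2en/p}$. The resulting pair $(X,D_3)$
is lc at $z$, has $\{z\}$ as an lc centre, and is lc at no point of $\Sigma$. By
\eqref{eq:m}, all the choices can be made so that $D_3\sim_\QQ tL$ with $t<m$.

Choose $q'$ such that $q'L\otimes\fm_z$ is globally generated, and $\eta'>0$
such that $t+\eta'q'<m$. For $0<\varepsilon\ll\eta'$, consider
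\[
  \JJ:=\II\bigl((1-\varepsilon)\phi_{D_3}+\eta'\phi_{\fm_z}\bigr).
\]
The set $V(\JJ)$ contains $\Sigma$ and $z$. The point $z$ is isolated in it,
because $(X,(1-\varepsilon)D_3)$ is klt near $z$. By \ref{F:Nadel}, the map
$H^0(X,A)\to H^0(X,A\otimes\OO_X/\JJ)$ is surjective. So there is a section of
$A$ which is non-zero at $z$ and vanishes on $V(\JJ)\setminus\{z\}$, hence on
$\Sigma$. This contradicts the choice of $\Sigma$.
\end{proof}

\begin{cor}[Theorem \ref{thm:rank-intro}]\label{cor:rank}
The inequality \eqref{eq:m}, and hence $h^0(X|Z,K_X+mL)>r$, holds in each of the
following cases:
\begin{enumerate}
\item $m\geq23n$ and $r=2\binom{n+\lfloor d/4\rfloor}{n}$;
\item $m\geq5n(1+r^{1/d})$.
\end{enumerate}
\end{cor}

\begin{proof}
Note that $\sum_{p=1}^n(n/p)^\alpha\leq n/(1-\alpha)$ for $0<\alpha<1$. Case (2)
follows at once, since $2\sqrt{2e}<5$.

In case (1) with $n=1$, the right-hand side of \eqref{eq:m} is $3\sqrt{2e}<23$.
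Let $n\geq2$, and set $r_p:=2\binom{n+\lfloor p/4\rfloor}{n}$. It is claimed
that
\[
  r_p\leq(5en/p)^{p/4}\qquad\text{for }1\leq p\leq n .
\]
For $p\leq3$ this holds because $r_p=2$, $(10e)^{1/4}>2$ and $(5e)^{1/2}>2$. For
$k:=\lfloor p/4\rfloor\geq1$, the inequality $k!\geq2(k/e)^k$ gives
$r_p\leq\bigl(e(n+k)/k\bigr)^k$. The function $a\mapsto\bigl(e(n+a)/a\bigr)^a$
is increasing, and its value at $a=p/4$ is at most $(5en/p)^{p/4}$. This proves
the claim.

With $p':=\max\{p,d\}$, it follows that
$r^{1/p'}\leq r_{p'}^{1/p'}\leq(5en/p)^{1/4}$. The right-hand side of
\eqref{eq:m} is thus at most
\[
  \sqrt{2e}\,\bigl(2+4(5e)^{1/4}\bigr)\,n<22.6\,n . \qedhere
\]
\end{proof}

\subsection{Base loci of systems with assigned multiplicity}

\begin{cor}\label{cor:base}
Let $S\subset X$ be a set of one or two points, with ideal sheaf $\fm$. Define a
line bundle $A$ and integers $k_1\leq\dots\leq k_n$ in either of the following
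ways:
\begin{enumerate}
\item\label{item:linear} $A=K_X+23nL$ and $k_d=\lfloor d/4\rfloor+1$;
\item\label{item:lambda} $A=K_X+5n\bigl(1+(n+1)^\lambda\bigr)L$ and
  $k_d=\lambda d$, for some integer $\lambda\geq1$.
\end{enumerate}
Let $\fb_d\subset\fm^{k_d}$ be the base ideal of the space of sections
$H^0(X,A\otimes\fm^{k_d})$. Then $\dim V(\fb_d)<d$ for $d=1,\dots,n$.
\end{cor}

\begin{proof}
Suppose that $V(\fb_d)$ contains a subvariety $Z$ of dimension $d$. Then
$H^0(X,A\otimes\fm^{k_d})$ lies in the kernel of the restriction to $Z$, so
\[
  h^0(X|Z,A)\leq\dim\OO_X/\fm^{k_d}\leq2\binom{n+k_d-1}{n}.
\]
In case (1), this contradicts Corollary \ref{cor:rank}(1). In case (2), the
right-hand side is at most $2(n+1)^{\lambda d-1}\leq(n+1)^{\lambda d}$. This
contradicts Corollary \ref{cor:rank}(2) with $r=(n+1)^{\lambda d}$.
\end{proof}

\section{Improvement to the results of Demailly and Siu on very ampleness}
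\label{sec:very-ample}

\subsection{Extension of jets with a sequence of base ideals}

Let $F$ be a line bundle, $B$ an effective $\QQ$-divisor, and $S$ a non-empty
finite set with ideal sheaf $\fm$. The sheaf $(K_X+F)\otimes\II(\phi_B)$ is said
to \emph{generate $s$-jets at $S$} if the map
\begin{equation}\label{eq:jets}
  H^0\bigl(X,(K_X+F)\otimes\II(\phi_B)\bigr)\longrightarrow
  H^0\Bigl(X,(K_X+F)\otimes\frac{\II(\phi_B)}{\fm^{s+1}\,\II(\phi_B)}\Bigr)
\end{equation}
is surjective.

\begin{thm}\label{thm:jets}
Let $A$ be a line bundle and let $1\leq k_1\leq\dots\leq k_n$ be integers.
Suppose that, for each $d=1,\dots,n$, there is an ideal sheaf
$\fb_d\subset\fm^{k_d}$ such that $A\otimes\fb_d$ is globally generated and
$\dim V(\fb_d)<d$. For an integer $s\geq0$, set
\[
  \gamma:=\frac{s}{k_1}+\sum_{d=1}^n\frac1{k_d}\;.
\]
If $F-B-\gamma A$ is ample, then $(K_X+F)\otimes\II(\phi_B)$ generates $s$-jets
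at $S$.
\end{thm}

\begin{proof}
The line bundle $A$ is nef, as its base locus lies in the finite set $V(\fb_1)$.
Trivialise $K_X+F$ near $S$, and let $\xi$ be a non-zero linear functional on
the target of \eqref{eq:jets}. It suffices to find a global section on which
$\xi$ does not vanish. The notions of Section \ref{sec:deficit} are used with
respect to this $\xi$.

Admissible weights $\vphi_n,\dots,\vphi_0$ are defined by descending induction.
Put $\vphi_n:=0$. Given $\vphi_d$ with $d\geq1$, let $c_d\geq0$ be the largest
number such that
\[
  \vphi_{d-1}:=\vphi_d+c_d\,\phi_{\fb_d}
\]
is admissible. It exists, because the set of such numbers is closed by Lemma
\ref{lem:closed} and bounded by Proposition \ref{prop:deficit}. By its
maximality, $\fb_d$ is critical for $\vphi_{d-1}$.

Write $\delta_d:=\dfc(\vphi_d)\geq0$. Proposition
\ref{prop:deficit}(\ref{item:drop}) with $\fc=0$ gives
\[
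  c_dk_d\leq\delta_d-\delta_{d-1}\qquad\text{for }1\leq d\leq n .
\]
Proposition \ref{prop:deficit}(\ref{item:cap}), with $\fc=\fb_{d+1}$ if $d<n$
and with $\fc=0$ if $d=n$, gives
\[
  \delta_d\leq d+s\qquad\text{for }1\leq d\leq n .
\]
Put $1/k_{n+1}:=0$. Since the $k_d$ are non-decreasing, summation by parts
yields
\[
  \sum_{d=1}^nc_d
  \leq\sum_{d=1}^n\frac{\delta_d-\delta_{d-1}}{k_d}
  \leq\sum_{d=1}^n(d+s)\Bigl(\frac1{k_d}-\frac1{k_{d+1}}\Bigr)=\gamma .
\]

Choose $\nu>0$ such that $F-B-(\gamma+\nu)A$ is ample. The weight $\vphi_0$ is
admissible, and $\vphi_0+\nu\phi_{\fb_1}$ is not. So there is $t\in[0,1)$ such
that the ideals
\[
  \JJ_1:=\II(\phi_B+t\vphi_0+t\nu\phi_{\fb_1})\;\subset\;
  \JJ_0:=\II(\phi_B+t\vphi_0)\;\subset\;\II(\phi_B)
\]
satisfy $\xi(\JJ_1)=0$ and $\xi(\JJ_0)\neq0$. The quotient $\JJ_0/\JJ_1$ is
supported in the finite set $V(\fb_1)$. Hence $\xi$ induces a non-zero
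functional on the space of global sections of $(K_X+F)\otimes\JJ_0/\JJ_1$.

Since $A$ is nef, $F-B-t\bigl(\nu+\sum_dc_d\bigr)A$ is ample. By \ref{F:Nadel},
$H^1\bigl(X,(K_X+F)\otimes\JJ_1\bigr)=0$. So every section of
$(K_X+F)\otimes\JJ_0/\JJ_1$ extends to a global section of
$(K_X+F)\otimes\JJ_0$, and $\xi$ does not vanish on all of these extensions.
\end{proof}

\begin{remark}
If all the $k_d$ are equal to $k$, then $\gamma=(n+s)/k$, and the theorem is the
usual criterion by Seshadri constants (\cite[\S5.1]{Laz}). The gain comes from
letting $k_d$ grow with $d$. For one point, the $k_d$ are lower bounds for the
successive minima of $A$ in the sense of Ambro and Ito \cite{AI}.
\end{remark}

\subsection{Proof of the main theorem}

\begin{thm}\label{thm:main}
Let $F$ be a line bundle and $B$ an effective $\QQ$-divisor on $X$, and let
$s\geq0$ be an integer. Assume one of the following:
\begin{enumerate}
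\item $F-B-\bigl(4\log(n+4)+s-2\bigr)(K_X+23nL)$ is ample;
\item $F-B-K_X-5(n+1)^{s+3+\log n}L$ is nef.
\end{enumerate}
Then $(K_X+F)\otimes\II(\phi_B)$ generates $s$-jets at every set of one or two
points of $X$.
\end{thm}

\begin{proof}
In both cases Theorem \ref{thm:jets} is applied to the ideals $\fb_d$ of
Corollary \ref{cor:base}. Recall that the line bundle $A$ there is nef.

(1) Take $A$ and $k_d$ as in Corollary \ref{cor:base}(\ref{item:linear}). Then
$k_1=1$. The value $1$ is taken by at most three of the $k_d$, and each larger
value by at most four. So
\[
  \gamma\leq s+3+4\sum_{k=2}^{\lfloor n/4\rfloor+1}\frac1k
  \leq s+3+4\log\frac{n+4}{4}<4\log(n+4)+s-2 ,
\]
because $4\log4>5$. Hence $F-B-\gamma A$ is ample.

(2) Take $A$ and $k_d$ as in Corollary \ref{cor:base}(\ref{item:lambda}), with
$\lambda:=\lceil\log n\rceil+s+1$. Then $\gamma\leq(s+1+\log n)/\lambda\leq1$.
Moreover,
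\[
  5n\bigl(1+(n+1)^\lambda\bigr)<5(n+1)^{\lambda+1}\leq5(n+1)^{s+3+\log n}.
\]
So $F-B-A$ is ample, and therefore so is $F-B-\gamma A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-intro} and Corollary \ref{cor:main-intro}]
A line bundle which generates $1$-jets at every set of one or two points is very
ample. Theorem \ref{thm:main} is applied with $B=0$ and $s=1$. Write
$A:=K_X+23nL$, which is nef, and $\beta:=4\log(n+4)-1$.

For Theorem \ref{thm:main-intro}(1), take $F=(j-1)A+23nL$. Then $K_X+F=jA$, and
$F-\beta A$ is ample since $j-1\geq\beta$. For Theorem \ref{thm:main-intro}(2),
take $F=K_X+mL$ in the second case of Theorem \ref{thm:main}.

Suppose now that $\tau L-K_X$ is nef, so that $(23n+\tau)L-A$ is nef. The first
case of Theorem \ref{thm:main} shows that
\[
  K_X+mL+N\text{ is very ample for }m>\beta(23n+\tau)
  \text{ and every nef line bundle }N .
\]
This gives the first assertion of Corollary \ref{cor:main-intro}. Statement (1)
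of the corollary is the case $\tau=n$ and $N=0$. Statement (2) is the case
$\tau=0$ and $N=-K_X$. Statement (3) is the case $L=K_X$, $\tau=1$ and $N=0$,
with $m-1$ in place of $m$.
\end{proof}

\begin{remark}
For $s=0$, Theorem \ref{thm:main}(1) is a uniform global generation theorem for
multiplier ideal sheaves. The classical statement, due to Siu (see
\cite[\S9.4]{Laz}), uses $n$ copies of a very ample line bundle. Here
$O(\log n)$ copies of $K_X+23nL$ suffice.
\end{remark}

\end{document}
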